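\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ccr}{c_{\mathrm{cr}}}
\newcommand{\lcr}{\lambda_{\mathrm{cr}}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}

\title[Solitary waves and vortex breakdown]{Large-amplitude solitary waves on columnar vortices and vortex breakdown}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We develop a global existence theory for axisymmetric solitary waves traveling along a columnar vortex in an unbounded ideal fluid. The vorticity of the column may be any nonincreasing, sufficiently localized profile, so the Rankine and Lamb--Oseen vortices are included. If $V$ is the swirl velocity, then waves exist exactly for the speeds between the linear long-wave speed and $(2\int_0^\infty V^2\,dr/r)^{1/2}$. One connected set of waves realizes all of these speeds. It bifurcates from the column, passes through a wave with a single stagnation point, and contains waves that enclose arbitrarily large bubbles of fluid at rest. The latter are exact solutions of the Euler equations exhibiting vortex breakdown.

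The proof combines global bifurcation in a class of monotone functions with a flow force inequality that prevents the waves from broadening into fronts.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A slender vortex carried by an axial stream can abruptly swell, form a stagnation point on its axis, and pass around a bubble of almost motionless fluid. This is \emph{vortex breakdown}. It is seen above delta wings, in tornadoes and in swirl combustors; see the survey \cite{Leibovich78}.

One of the main explanations treats the bubble as a large wave. Kelvin \cite{Kelvin} found the linear waves on a vortex column. Benjamin \cite{Benjamin62,Benjamin67} based a theory of breakdown on the speed of the longest of them and on pairs of conjugate columnar flows, which were analyzed further by Fraenkel \cite{Fraenkel}. Weakly nonlinear solitary waves were derived by Benjamin \cite{Benjamin67}, Pritchard \cite{Pritchard} and Leibovich \cite{Leibovich70}. Leibovich and Kribus \cite{LK} continued such waves numerically in a pipe and found that they grow until the flow on the axis stagnates. An asymptotic description of waves with recirculating cores is given in \cite{DG}.

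A second line of work starts from the bubble. Keller, Egli and Exley \cite{KEE} studied transitions to a columnar state with a stagnant core. Wang and Rusak \cite{WR} analyzed states with stagnant zones variationally in a pipe of finite length. Billant, Chomaz and Huerre \cite{BCH} applied Bernoulli's law along the axis and obtained a necessary condition for breakdown, which agreed with their experiments on swirling jets.

These works raise a basic question about the Euler equations. Do the solitary waves on a vortex persist until a bubble forms, and for which speeds do they exist? To the best of our knowledge, no earlier theorem produces such large waves, or a bounded breakdown bubble, on a vortex column in unbounded fluid. We answer the question for every column with monotone, localized vorticity and no axial shear. The range of speeds is found exactly. Its lower end is Benjamin's critical speed, and its upper end is the threshold of \cite{BCH}.

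Our strategy comes from water waves. Sinambela \cite{Sinambela}, building on Wheeler \cite{Wheeler} and Chen, Walsh and Wheeler \cite{CWW}, continued solitary waves in a two-layer stratified fluid up to the onset of stagnation. The central idea there is that monotone waves can lose compactness only by broadening into a front, and that conservation of the flow force can rule fronts out. We carry this idea over to swirling flow, where we are also able to continue the waves beyond stagnation.

\subsection{Governing equation}
Let $(x,r,\vartheta)$ be cylindrical coordinates in $\R^3$. In a frame moving with the wave, the velocity $\mathbf u$ and pressure $P$ satisfy
\begin{equation}\label{euler}
\mathbf u\cdot\nabla\mathbf u+\nabla P=0,\qquad \nabla\cdot\mathbf u=0,
\end{equation}
and $\mathbf u$ approaches the column $c\,\mathbf e_x+V(r)\mathbf e_\vartheta$ at infinity. Here $c>0$ is the wave speed. Equivalently, the wave is stationary and $c$ is the speed of the oncoming stream. We write $rV(r)=\int_0^r\omega(\rho)\rho\,d\rho$ and assume throughout that the axial vorticity $\omega$ satisfies
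\begin{equation}\label{hyp}
\omega\not\equiv0,\qquad \omega\text{ is nonincreasing},\qquad 0\le\omega(r)\le C(1+r)^{-4}.
\end{equation}
Jumps in $\omega$ are allowed. Set
\[
y:=\tfrac12r^2,\qquad K(y):=rV(r),\qquad N(y):=\frac{K(y)K'(y)}{y}=\frac{2\omega(r)V(r)}{r}.
\]
The function $N$ is Rayleigh's discriminant. Since $2V/r$ is the mean of $\omega$ over a disk, \eqref{hyp} implies that
\begin{equation}\label{Nprop}
N\text{ is nonincreasing},\qquad 0\le N(y)\le C(1+y)^{-3}.
\end{equation}
We take $N$ to be right continuous on $[0,\infty)$.

We look for flows in which all moving fluid comes from upstream. The circulation and the total head on each stream surface are then those of the column, so
\begin{equation}\label{ansatz}
\mathbf u=c\psi_y\,\mathbf e_x-\frac{c\psi_x}{r}\,\mathbf e_r+\frac{K(\psi)}{r}\,\mathbf e_\vartheta,\qquad P=H(\psi)-\tfrac12|\mathbf u|^2,\qquad H'=\tfrac12N .
\end{equation}
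Here $\psi=\psi(x,y)\ge0$ is the stream function, and the column itself is $\psi=y$. With $\lambda:=1/c^2$, the Euler equations reduce to the Bragg--Hawthorne equation
\begin{equation}\label{BH}
2\psi_{yy}+\frac{\psi_{xx}}{y}=\lambda N(\psi)\Big(1-\frac{\psi}{y}\Big)\one_{\{\psi>0\}} .
\end{equation}
Where $\psi=0$ off the axis, the fluid is at rest and the pressure is constant. This is the stagnant-zone model of \cite{KEE,WR}.

It is convenient to measure the disturbance by
\[
v:=1-\psi/y,
\]
viewed as a function of $z=(x,\xi)\in\R\times\R^4$ with $|\xi|=r$. A \emph{solitary wave} is a solution of \eqref{BH} such that
\begin{equation}\label{class}
v\in C_0(\R^5)\cap W^{2,p}_{\loc}(\R^5)\ \text{ for all }p<\infty,\qquad v\not\equiv0,\qquad 0\le v\le1,\qquad\psi_y\ge0 ,
\end{equation}
where $C_0$ denotes the continuous functions vanishing at infinity. Thus the stream surfaces are displaced outward and there is no reversed flow. For such a wave, $\mathbf u$ and $P$ are continuous, belong to $W^{1,p}_\loc(\R^3)$, and satisfy \eqref{euler} almost everywhere. In particular there is no vortex sheet. A solitary wave is \emph{monotone} if $v$ is even in $x$ and nonincreasing in both $|x|$ and $r$.

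Two speeds are attached to the column:
\begin{equation}\label{speeds}
\ccr^2:=\sup_{\substack{\Phi(0)=0\\ 0\ne\Phi'\in L^2}}\frac{\int_0^\infty N\Phi^2\,dy/y}{2\int_0^\infty(\Phi')^2\,dy},
\qquad
c_*^2:=\int_0^\infty N\,dy=2\int_0^\infty\frac{V^2}{r}\,dr .
\end{equation}
The first is the speed of infinitely long linear waves. The number $c_*^2/2$ is the difference between the ambient pressure and the pressure on the axis. Since $\Phi(y)^2\le y\int(\Phi')^2$, we always have $c_*\ge\sqrt2\,\ccr$.

\subsection{Statement of results}

\begin{theorem}[Large-amplitude solitary waves]\label{thm:main}
Assume \eqref{hyp}. There is a set $\mathscr C$ of monotone solitary waves $(c,v)$ such that $\mathscr C\cup\{(\ccr,0)\}$ is connected in $\R\times C_0(\R^5)$ and the following hold.
\begin{enumerate}[label=\normalfont(\alph*)]
\item\label{m:range} \textup{(Full range of speeds)} For every $c\in(\ccr,c_*)$, the set $\mathscr C$ contains a wave of speed $c$.
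\item\label{m:crit} \textup{(Critical columnar flow)} On $\mathscr C$, we have $\|v\|_{L^\infty}\to0$ as $c\searrow\ccr$.
\item\label{m:stag} \textup{(Stagnation point)} The set $\mathscr C$ contains a wave whose velocity vanishes at the origin and nowhere else.
\item\label{m:bubble} \textup{(Breakdown bubble)} For every $R>0$ there is $c_R<c_*$ such that each wave in $\mathscr C$ with $c>c_R$ has $\mathbf u=0$ throughout the ball of radius $R$ about the origin.
\end{enumerate}
\end{theorem}

The range in part \ref{m:range} cannot be enlarged, even if one allows waves that are not monotone.

\begin{theorem}[Bounds on the speed]\label{thm:speed}
Assume \eqref{hyp}. Every solitary wave satisfies $\ccr<c<c_*$.
\end{theorem}

\begin{remark}\normalfont
\begin{enumerate}[label=(\roman*)]
\item For the Rankine vortex with core radius $a$ and angular velocity $\Omega$, solitary waves exist if and only if
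\[
\sqrt2<\frac{2\Omega a}{c}<j_0=2.4048\ldots,
\]
where $j_0$ is the first zero of the Bessel function $J_0$. For the Lamb--Oseen vortex $V=\frac{\Gamma}{2\pi r}(1-e^{-r^2/a^2})$, one finds $c_*=\sqrt{2\log2}\,\Gamma/(2\pi a)$.
\item The inequality $c<c_*$ says that the stagnation pressure on the axis lies below the ambient pressure. This is the condition of \cite{BCH}. By Theorem~\ref{thm:speed} it is necessary for any solitary wave, with or without a bubble. By Theorem~\ref{thm:main}\ref{m:bubble} it is sharp.
\item For a monotone wave, $\psi_y\ge1-v$, and $\mathbf u$ vanishes exactly on the compact set $\{v=1\}$. The bubble is therefore bounded and star-shaped, and the axial velocity is positive outside it.
\item We do not show that $\mathscr C$ is a curve. Nor do we treat uniqueness, stability, pipes, or columns with axial shear.
\end{enumerate}
\end{remark}

\subsection{Plan of the paper}
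In Section~\ref{sec:form} we rewrite \eqref{BH} as a semilinear equation in $\R^5$, using the transformation introduced by Ni \cite{Ni} for vortex rings. We also define the flow force. Section~\ref{sec:lin} treats the linearized problem.

Section~\ref{sec:qual} contains the main new estimates. After proving Theorem~\ref{thm:speed}, we show that every columnar flow conjugate to the given one has strictly larger flow force. This excludes broadening, which does occur for internal waves in a channel, where fronts exist \cite{TVB,CWWfronts}. Since the cross-section is unbounded, the waves can also escape in the radial direction, a possibility with no counterpart in \cite{Sinambela,CWW}. We use a virial inequality to show that this happens only as $c\to c_*$, and that it forces a bubble to form.

The center manifold and analytic continuation methods of \cite{Sinambela} are not available here. The transversal operator has no spectral gap, and the nonlinearity is discontinuous. In Section~\ref{sec:trunc} we instead apply a topological bifurcation theorem to a truncated problem, in the spirit of \cite{AmickToland,Amick}. In Section~\ref{sec:large} we remove the truncation and prove Theorem~\ref{thm:main}. The results that we quote are stated in Appendix~\ref{sec:app}.

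\section{Formulation}\label{sec:form}

\subsection{Normalization and notation}
Choose the unit of length so that $N(1)>0$, and set $\lcr:=1/\ccr^2$ and $\lambda_*:=1/c_*^2$. Thus $\lambda_*<\lcr$. We use the abbreviations
\[
w:=\psi_y,\qquad q:=\psi/y=1-v,\qquad\varphi:=y-\psi=yv ,
\]
so that $w=q+yq_y$ and $\varphi_y=1-w$. Integrals in $y$ or $s$ are over $(0,\infty)$ unless other limits are shown.

\subsection{Five-dimensional formulation}
We have $2\psi_{yy}=2yq_{yy}+4q_y=\Delta_\xi q$. Hence \eqref{BH} is the case $L=\infty$ of
\begin{equation}\label{PL}
-\Delta v=\lambda\one_{Q_L}N\big(y(1-v)\big)\,v\,\one_{\{v<1\}}\qquad\text{in }\R^5 ,
\end{equation}
where $Q_L:=\{|x|<L,\ r<L\}$ and $1\le L\le\infty$. By a \emph{solution} of \eqref{PL} we mean a function of $x$ and $r$ that has the regularity in \eqref{class}, satisfies $0\le v\le1$, and solves \eqref{PL} almost everywhere. Solutions are superharmonic, so the nontrivial ones are positive.

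Let $\cK$ be the closed cone of those $v\in C_0(\R^5)$ that depend only on $|x|$ and $r$ and are nonincreasing in each. Put $\cK_1:=\{v\in\cK:v\le1\}$. The monotone solitary waves are exactly the nontrivial solutions in $\cK_1$ with $L=\infty$.

For $v\in\cK_1$, the function $\psi(x,\cdot)$ is strictly increasing wherever it is positive. So for each $s>0$ there is a unique $Y(x,s)$ with $\psi(x,Y(x,s))=s$. We measure the amplitude by
\[
b=b(v):=Y(0,1)\ge1 ,
\]
which is a continuous function on $\cK_1$. Since $q(0,b)=1/b$, monotonicity gives
\begin{equation}\label{Ybound}
q(x,y)\ge\frac1b\ \text{ for }y\ge b,\qquad q(0,y)\le\frac1b\ \text{ for }y\le b,\qquad s\le Y(x,s)\le b\max\{1,s\}.
\end{equation}

The discontinuities of $N$ form a countable subset of $(0,\infty)$. If $v$ is nonincreasing in $r$, then $y(1-v)^+$ takes each positive value only on a null set. For such $v$ it follows that
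\begin{equation}\label{aeconv}
v_n\to v\text{ pointwise}\quad\Longrightarrow\quad N\big(y(1-v_n)^+\big)\to N\big(y(1-v)^+\big)\ \text{ a.e.}
\end{equation}

Let $G(z)=1/(8\pi^2|z|^3)$ be the Newtonian kernel in $\R^5$.

\begin{lemma}[Decay]\label{lem:decay}
Let $v$ solve \eqref{PL}, and let $g$ be the right-hand side. Then $v=G*g$, the gradient $\nabla v$ vanishes at infinity, and
\begin{equation}\label{decay}
v\le C(1+r)^{-2},\qquad|\nabla v|\le C(1+r)^{-3}.
\end{equation}
If $v\in\cK_1$, then $C$ depends only on $N$ and on upper bounds for $\lambda$ and $b$.
\end{lemma}
\begin{proof}
Since $v\in C_0$, we have $\psi\ge y/2$ for large $y$. So \eqref{Nprop} gives $0\le g\le C(1+r)^{-6}$. For $v\in\cK_1$ we use \eqref{Ybound} instead, which gives the stated dependence of $C$. Integrating $G$ and $|\nabla G|$ in $x$ yields multiples of $|\xi|^{-2}$ and $|\xi|^{-3}$. Convolving these in $\R^4$ with $(1+|\xi|)^{-6}$ shows that $G*g$ satisfies \eqref{decay}. As $g\le Cv$ vanishes at infinity, so do $G*g$ and its gradient. Liouville's theorem now gives $v=G*g$.
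\end{proof}

In terms of $y$, the bounds \eqref{decay} read
\begin{equation}\label{decayy}
0\le\varphi\le C,\qquad|1-w|\le C(1+y)^{-1},\qquad|\psi_x|\le Cy(1+y)^{-3/2}.
\end{equation}
These justify the integrations in $y$ below, and they allow us to pass to limits by dominated convergence. Identities involving $d/dx$ are meant in the sense of distributions.

\subsection{Flow force}
Define $E(y,\psi):=\int_\psi^yN(s)(1-s/y)\,ds\ge0$ and
\[
\cA(x):=\int\frac{\psi_x^2}{2y}\,dy,\qquad\cB(x):=\int(1-w)^2\,dy,\qquad\cP(x):=\int E(y,\psi)\,dy .
\]
The \emph{flow force} is
\[
\mathscr S:=\cB-\cA-\lambda\cP .
\]
This is Benjamin's invariant \cite{Benjamin62}, normalized to vanish on the column. When $v$ is nonincreasing in $r$, Fubini's theorem gives
\begin{equation}\label{Pformula}
\cP=\int N(s)\int_s^{Y}\Big(1-\frac sy\Big)\,dy\,ds=\int N(s)\Big(Y-s-s\log\frac Ys\Big)\,ds .
\end{equation}

\begin{lemma}\label{lem:force}
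Let $v$ solve \eqref{PL}. If $L=\infty$, then $\mathscr S\equiv0$. If $L<\infty$, then $\mathscr S(x)\le0$ for $|x|<L$.
\end{lemma}
\begin{proof}
Multiply \eqref{BH} by $\psi_x$, which vanishes on $\{\psi=0\}$. This gives
\[
\partial_x\Big((1-w)^2-\frac{\psi_x^2}{2y}-\lambda E\Big)=\partial_y\big(2(w-1)\psi_x\big).
\]
For $L=\infty$, integrating in $y$ shows that $\mathscr S$ is constant. Its limit as $x\to\infty$ is zero.

For $L<\infty$, let $\cP_L:=\int_0^{L^2/2}E\,dy\le\cP$. The same computation shows that $\cB-\cA$ vanishes for $x\ge L$, and that $\cB-\cA-\lambda\cP_L$ is constant for $|x|\le L$. That constant is therefore $-\lambda\cP_L(L)\le0$.
\end{proof}

\section{Linearized operators}\label{sec:lin}

\subsection{Sturm--Liouville problem}

\begin{lemma}\label{lem:Phi}
There is a bounded, concave, nondecreasing function $\Phi$ with $\Phi(0)=0$, $0<\Phi'(0)<\infty$ and
\begin{equation}\label{SL}
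2\Phi''+\lcr\frac{N\Phi}{y}=0 .
\end{equation}
The function $v_0(\xi):=\Phi(y)/y$ is comparable to $(1+r)^{-2}$, and it solves $-\Delta v_0=\lcr Nv_0$.
\end{lemma}
\begin{proof}
Take a maximizing sequence in \eqref{speeds} with $\Phi\ge0$ and $\int(\Phi')^2=1$. A subsequence converges locally uniformly. Since $\Phi^2/y\le1$ and $N\in L^1$, the numerators converge, so a maximizer $\Phi\ge0$ exists. Its Euler--Lagrange equation is
\[
\Phi'(y)=\frac{\lcr}{2}\int_y^\infty\frac{N(s)\Phi(s)}{s}\,ds .
\]
Because $\Phi(s)\le\sqrt s$, the right side is bounded and is $O(y^{-5/2})$. The assertions follow.
\end{proof}

\subsection{Solutions without stagnation}

\begin{lemma}\label{lem:small}
Let $v\in\cK_1$ be a nontrivial solution of \eqref{PL} with $\kappa:=v(0)<1$. Then
\begin{enumerate}[label=\normalfont(\alph*)]
\item\label{s:low} $\lambda\ge(1-\kappa)\lcr$;
\item\label{s:up} $\lambda\int Nf^2\,dz\le\int|\nabla f|^2\,dz$ for every Lipschitz $f$ with compact support in $Q_L$.
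\end{enumerate}
Moreover, if the inequality in \ref{s:up} holds for all compactly supported Lipschitz $f$ on $\R^5$, then $\lambda\le\lcr$.
\end{lemma}
\begin{proof}
Put $\tilde N(y):=N((1-\kappa)y)$ and $\tilde v:=v_0(\sqrt{1-\kappa}\,\xi)$. By Lemma~\ref{lem:Phi} and Liouville's theorem, $\tilde v=(1-\kappa)\lcr\,G*(\tilde N\tilde v)$. By Lemma~\ref{lem:decay}, the number $\mu:=\sup v/\tilde v$ is finite and positive. Since $N$ is nonincreasing,
\[
v\le\lambda\,G*(\tilde Nv)\le\frac{\lambda\mu}{(1-\kappa)\lcr}\,\tilde v ,
\]
and \ref{s:low} follows.

Next, $\psi\le y$ gives $-\Delta v\ge\lambda N(y)v$ in $Q_L$. Testing with $f^2/v$ proves \ref{s:up}.

For the last claim take $f=\chi(x/\ell)\chi(r/\rho)v_0$, where $\chi$ is a cutoff function equal to $1$ near $0$. Let $\ell\to\infty$ and then $\rho\to\infty$. The Rayleigh quotient of $f$ tends to $\lcr$.
\end{proof}

\section{Qualitative properties}\label{sec:qual}

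\subsection{Bounds on the speed}
We start from the radial momentum balance with a general weight.

\begin{lemma}\label{lem:identity}
Let $v$ be a solitary wave. Let $m=m(y,\psi)$ be one of the weights $y-\psi$, $\Phi(\psi)$, or $(1-y/k)^+$ with $k>0$. Set $M(x):=\int m\psi_xw\,dy/y$. Then $M(\pm\infty)=0$, and
\begin{equation}\label{identity}
\begin{split}
M'&+m(0,0)\big(1-w(x,0)^2\big)+\int(1-w^2)(m_y+wm_\psi)\,dy\\
&+\int\frac{\psi_x^2}{2y}\Big(m_y-wm_\psi-\frac my\Big)\,dy=\lambda\int N(\psi)\,v\,m\,w\,dy .
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
Multiply \eqref{BH} by $mw$. The indicator function can be dropped, because $w=0$ almost everywhere on $\{\psi=0\}$. The left side becomes
\[
\partial_x\Big(\frac{m\psi_xw}{y}\Big)+\partial_y\Big(m(w^2-1)-\frac{m\psi_x^2}{2y}\Big)+(1-w^2)(m_y+wm_\psi)+\frac{\psi_x^2}{2y}\Big(m_y-wm_\psi-\frac my\Big).
\]
In each case $m$ is bounded along the solution, so we may integrate in $y$ using \eqref{decayy}. The limits of $M$ follow from Lemma~\ref{lem:decay}.
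\end{proof}

The use of the critical eigenfunction as a weight, in the second half of the next proof, is modeled on \cite[Section 4.1]{Sinambela} and \cite[Section 4]{CWW}.

\begin{proof}[Proof of Theorem~\ref{thm:speed}]
Suppose first that $\lambda\le\lambda_*$, and take $m=y-\psi=\varphi$. Then \eqref{identity} reads
\[
M'+\int(1-w)^2(1+w)\,dy+\int\frac{\psi_x^2}{2y}(q+w)\,dy=\lambda\int N(\psi)\frac{\varphi^2}{y}\,w\,dy .
\]
We have $w\ge0$, $\varphi^2\le y\cB$ and $\int N(\psi)w\,dy=1/\lambda_*$. The right side is thus at most $\cB$, and so
\[
M'\le-\int w(1-w)^2\,dy .
\]
Since $M(\pm\infty)=0$, the continuous function $w$ takes only the values $0$ and $1$. As $w\to1$ for large $y$, we get $w\equiv1$ and $v\equiv0$, a contradiction.

Suppose next that $\lambda\ge\lcr$, and take $m=\Phi(\psi)$. By \eqref{SL} and an integration by parts, the right side of \eqref{identity} is at least
\[
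-2\int\partial_y\big(\Phi'(\psi)\big)\Big(\psi-\frac{\psi^2}{y}\Big)\,dy=2\int\Phi'(\psi)\,(w-2qw+q^2)\,dy .
\]
The last integral on the left of \eqref{identity} is nonpositive. Therefore
\[
M'\ge\int\Phi'(\psi)\big(2(w-2qw+q^2)-w(1-w^2)\big)\,dy=\int\Phi'(\psi)\big(2(q-w)^2+w(1-w)^2\big)\,dy .
\]
The last integrand is nonnegative, so it vanishes identically. Near the axis and for large $|x|$ we have $\Phi'(\psi)>0$ and $w>0$. Hence $q=w=1$ there, which contradicts $v>0$.
\end{proof}

\subsection{Nonexistence of fronts}
A front would connect the column to another $x$-independent flow with the same flow force. The next theorem shows that no such flow exists. That a neighboring conjugate flow has the larger flow force is a principle of Benjamin \cite{Benjamin62}; see also \cite{Fraenkel}. We need the inequality for all conjugate flows, including those with a stagnant core.

\begin{theorem}[Conjugate flows]\label{thm:conj}
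Let $v=v(r)\in W^{2,p}_\loc$, for all $p<\infty$, be nonincreasing with $0\le v\le1$ and $v\not\equiv0$. Suppose that $v$ satisfies \eqref{decay} and that $\psi=y(1-v)$ solves \eqref{BH}. Then $\mathscr S>0$.
\end{theorem}
\begin{proof}
As $v$ is superharmonic, $v>0$. Let $y_0\ge0$ be the largest zero of $\psi$. On $(y_0,\infty)$ we have $0<q<1$ and
\[
2w'=\lambda N(\psi)(1-q)\ge0 .
\]
Since $w\ge q$ and $w(\infty)=1$, it follows that $0\le w\le1$. The function $w$ is continuous and not identically $1$, so it takes values in $(0,1)$ on some interval.

Define
\[
\gamma(q):=1+\frac{q\log q}{1-q}=\sum_{j\ge1}\frac{(1-q)^j}{j(j+1)} .
\]
The series shows that $\gamma$ is convex on $[0,1]$, with $\gamma(0)=1$ and $\gamma(1)=0$. The elementary inequality $\log(1/w)>2(1-w)/(1+w)$ gives
\begin{equation}\label{logmean}
\gamma(w)<\frac{1-w}{1+w}\qquad\text{for }0<w<1 .
\end{equation}
Now substitute $s=\psi(y)$ in \eqref{Pformula} and use the equation to eliminate $N$:
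\[
\lambda\cP=\lambda\int_{y_0}^\infty N(\psi)\,y(1-q)\gamma(q)\,w\,dy=\int_{y_0}^\infty(w^2-1)'\,y\gamma(q)\,dy .
\]
By convexity,
\[
(y\gamma(q))'=\gamma(q)+\gamma'(q)(w-q)\le\gamma(w).
\]
We integrate by parts on $(y_1,\infty)$ and let $y_1\searrow y_0$. The boundary term at infinity vanishes, because $y\gamma(q)\le yv$ is bounded. The boundary term at $y_1$ is at most $y_1$. Using \eqref{logmean}, and $w=0$ on $(0,y_0)$, we obtain
\[
\lambda\cP\le y_0+\int_{y_0}^\infty(1-w^2)\gamma(w)\,dy<y_0+\int_{y_0}^\infty(1-w)^2\,dy=\cB .
\]
Since $\cA=0$, this is the claim.
\end{proof}

\subsection{Waves of large amplitude}
We now describe monotone waves for which $b$ is large. In this subsection, constants depend only on $N$. Recall that $\lambda_*<\lambda<\lcr$ by Theorem~\ref{thm:speed}. The first step shows that wide waves are slender.

\begin{lemma}[Virial inequality]\label{lem:virial}
Every monotone solitary wave with $b\ge2$ satisfies
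\begin{equation}\label{virial}
\int_0^X\cA\,dx\le CX\log b\quad\text{for all }X>0,\qquad\text{and}\qquad\cB\le\cA+Cb .
\end{equation}
\end{lemma}
\begin{proof}
Lemma~\ref{lem:force} gives $\cB=\cA+\lambda\cP$. By \eqref{Pformula} and \eqref{Ybound} we have $\cP\le Cb$, which proves the second bound.

Let $Z:=yw-\psi=y^2q_y\ge0$. Multiplying \eqref{BH} by $Z$ gives
\[
\partial_x\Big(\frac{\psi_xZ}{y}\Big)+\partial_y\Big(y\varphi_y^2-2\varphi\varphi_y-\frac{\psi_x^2}{2}\Big)+\frac{\psi_x^2}{y}+\varphi_y^2\le\lambda N(\psi)\,vZ\le\lambda N(\psi)(y-\psi)\,w .
\]
Set $J(x):=\int\psi_xZ\,dy/y$. Integrating in $y$ and using \eqref{Pformula}, we find
\[
J'+2\cA+\cB\le\lambda\int N(s)(Y-s)\,ds=\lambda\cP+\lambda\int N(s)\,s\log\frac Ys\,ds .
\]
The terms $\lambda\cP$ cancel because $\cB=\cA+\lambda\cP$. By \eqref{Ybound} and \eqref{Nprop}, what remains is
\[
J'+3\cA\le C\log b .
\]
Finally, $J(0)=0$ by evenness, and $J(X)\ge0$ because $\psi_x\ge0$ for $x\ge0$. Integrating over $(0,X)$ completes the proof.
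\end{proof}

\begin{theorem}[Large waves]\label{thm:large}
There are constants $b_0$ and $C$ with the following property. Let $v$ be a monotone solitary wave with $b\ge b_0$, and put $\delta:=b^{-1/4}(\log b)^{1/2}$. Then
\begin{enumerate}[label=\normalfont(\alph*)]
\item\label{l:speed} $0<\lambda/\lambda_*-1\le C\delta$;
\item\label{l:bubble} $v=1$ on the cylinder $\{|x|\le b^{3/4},\ r\le C^{-1}\delta^{-1/2}\}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Set $\ell:=b^{3/4}$.

\emph{Step 1: the flow is slow on a large cylinder.} Since $\int q_x^2\,y\,dy=2\cA$, the Cauchy--Schwarz inequality and \eqref{virial} give
\[
\int_{b/2}^b\big(q(2\ell,y)-q(0,y)\big)^2\,y\,dy\le4\ell\int_0^{2\ell}\cA\,dx\le C\ell^2\log b .
\]
On $[b/2,b]$ we have $q(0,y)\le1/b$ and $q(2\ell,y)\ge q(2\ell,b/2)$. Hence
\[
q(2\ell,b/2)\le\frac1b+\frac{C\ell(\log b)^{1/2}}{b}.
\]
By monotonicity, it follows that
\begin{equation}\label{slow}
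q\le C_1\delta\qquad\text{on }\{|x|\le2\ell,\ y\le b/2\}.
\end{equation}

\emph{Step 2: proof of \ref{l:speed}.} We apply \eqref{identity} with $m=(1-y/k)^+$ and $k:=b^{5/4}$. Here $m_\psi=0$ and $m_y-m/y\le0$. Also,
\[
\int_0^k(1-w^2)\,dy=2\varphi(x,k)-\int_0^k(1-w)^2\,dy\ge-\cB .
\]
Changing variables to $s=\psi$ on the right of \eqref{identity}, we get
\[
M'\ge\lambda\int N(s)\Big(1-\frac sY\Big)\Big(1-\frac Yk\Big)^+ds-1-\frac{\cB}{k}.
\]
Let $0\le x\le2\ell$. If $Y\le b/2$, then $s/Y=q(x,Y)\le C_1\delta$ by \eqref{slow}. Otherwise $s/Y\le2s/b$. Moreover, $Y/k\le b^{-1/4}\max\{1,s\}$ by \eqref{Ybound}. Thus
\[
\Big(1-\frac sY\Big)\Big(1-\frac Yk\Big)^+\ge1-\frac sY-\frac Yk\ge1-C\delta(1+s),
\]
and consequently
\begin{equation}\label{Mlower}
M'\ge\frac{\lambda}{\lambda_*}-1-C\delta-\frac{\cB}{k}\qquad\text{on }(0,2\ell).
\end{equation}

By \eqref{virial}, there is $x_1\in[\ell,2\ell]$ with $\cA(x_1)\le C\log b$, and then $\cB(x_1)\le Cb$. Since $v$ and $\Delta v$ are bounded by constants depending only on $N$, so is $\nabla v$. Hence $|\psi_x|w/y=|v_x|w\le C$ for $y\le1$. Using $w^2\le2+2(1-w)^2$ for $y\ge1$, we obtain
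\[
M(x_1)\le C+\big(2\cA(x_1)\big)^{1/2}\Big(\int_1^k\frac{w^2}{y}\,dy\Big)^{1/2}\le C(b\log b)^{1/2}=C\ell\delta .
\]
We also have $M(0)=0$, and \eqref{virial} gives $k^{-1}\int_0^{2\ell}\cB\,dx\le C\ell b^{-1/4}$. Integrating \eqref{Mlower} over $(0,x_1)$ now proves \ref{l:speed}.

\emph{Step 3: proof of \ref{l:bubble}.} We use the nondegeneracy argument for the obstacle problem \cite{Caffarelli}. Let
\[
\Sigma:=\{|x|\le2\ell,\ y\le1/(C_1\delta)\}\subset\R^5 .
\]
For large $b$, \eqref{slow} shows that $q\le C_1\delta\le1/2$ and $\psi\le1$ on $\Sigma$. Therefore
\[
\Delta q\ge c_0:=\tfrac12\lambda_*N(1)>0\qquad\text{in }\Sigma\cap\{q>0\}.
\]
Suppose that $B_1(z_0)\subset\Sigma$ and $q(z_0)>0$. The function $q-c_0|z-z_0|^2/10$ is subharmonic in $B_1(z_0)\cap\{q>0\}$. It is positive at $z_0$ and nonpositive where $q=0$. So it is positive at some point of $\partial B_1(z_0)$, which gives $C_1\delta>c_0/10$. This is false for large $b$. Hence $q$ vanishes at every point of $\Sigma$ at distance at least $1$ from $\partial\Sigma$.
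\end{proof}

\section{Existence theory for the truncated problem}\label{sec:trunc}

For $L<\infty$, let $\mathcal Z_L$ be the closure in $[0,\infty)\times\cK_1$ of the set of pairs $(\lambda,v)$ that solve \eqref{PL} with $v\ne0$.

\begin{theorem}\label{thm:trunc}
For each $L\in[1,\infty)$, the set $\mathcal Z_L$ contains an unbounded connected set $\mathscr C_L$ through a point $(\lambda_L,0)$. The numbers $\lambda_L$ are bounded independently of $L$.
\end{theorem}
\begin{proof}
For $v\in\cK$, define
\[
g[v]:=\one_{Q_L}N\big(y(1-v)^+\big)\,v,\qquad\mathcal F(\lambda,v):=\mathcal O\big(\lambda g[v]\big),
\]
where $\mathcal O$ is the solution operator of the obstacle problem in Theorem~\ref{thm:obstacle}. A fixed point of $\mathcal F(\lambda,\cdot)$ lies in $\cK_1$ and solves \eqref{PL}. We check the hypotheses of Theorem~\ref{thm:dancer}, taking for $\mathcal X$ the closure of $\cK-\cK$ in $C_0(\R^5)$.

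\emph{Invariance of the cone.} By \eqref{Nprop}, the function $g[v]$ is nonincreasing in $|x|$ and $r$. Consider Steiner symmetrization of $\mathcal F(\lambda,v)\ge0$ in $x$, or in $\xi\in\R^4$. It preserves the obstacle constraint. By the P\'olya--Szeg\H o and Hardy--Littlewood inequalities \cite{BS}, it does not increase the functional in Theorem~\ref{thm:obstacle}. The minimizer is unique, so it equals both of its symmetrizations. Hence $\mathcal F(\lambda,v)\in\cK$.

\emph{Compactness and continuity.} On bounded sets, $\mathcal F(\lambda,v)$ is the Newtonian potential of a uniformly bounded function supported in $\overline{Q_L}$. Such potentials form a precompact subset of $C_0$. By \eqref{aeconv}, the map $v\mapsto g[v]$ is continuous from $\cK$ to $L^p$ for all $p<\infty$. So $\mathcal F$ is continuous into $\dot H^1$, and by precompactness it is continuous into $C_0$. Clearly $\mathcal F(0,v)=\mathcal F(\lambda,0)=0$.

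\emph{Linearization.} If $\lambda$ is bounded and $\kappa:=\|v\|_{L^\infty}$ is small, then the obstacle is inactive and $\mathcal F(\lambda,v)=\lambda\,G*g[v]$. Put $Tv:=G*(\one_{Q_L}Nv)$. This operator is compact and preserves $\cK$. Convolution with $G$ maps $L^3(Q_L)$ into $C_0$, so
\[
\|\mathcal F(\lambda,v)-\lambda Tv\|_{L^\infty}\le C_L\lambda\kappa\,\|N((1-\kappa)y)-N(y)\|_{L^3(Q_L)}=o(\kappa).
\]
If $0\ne f\in\cK$ has compact support, then $Tf>0$ everywhere, so $Tf\ge\varepsilon f$ for some $\varepsilon>0$. Hence $T$ has positive spectral radius.

Theorem~\ref{thm:dancer} now yields $\mathscr C_L$. The point $(\lambda_L,0)$ is a limit of small nontrivial solutions. So Lemma~\ref{lem:small}\ref{s:up}, with one fixed $f$ supported in $Q_1$, bounds $\lambda_L$.
\end{proof}

\section{Large-amplitude existence theory}\label{sec:large}

From here on we label waves by $\lambda$ rather than by $c$. Let
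\[
\mathcal Z_\infty:=\{(\lambda,v):v\text{ is a monotone solitary wave}\}\cup\{(\lcr,0)\}.
\]

\subsection{Compactness}

\begin{lemma}[Local compactness]\label{lem:compact}
Let $L_n\in[1,\infty]$ tend to infinity, and let $(\lambda_n,v_n)\in\mathcal Z_{L_n}$. If $\lambda_n$ and $b(v_n)$ are bounded, then a subsequence converges in $\R\times C_0(\R^5)$ to a point of $\mathcal Z_\infty$.
\end{lemma}
\begin{proof}
A constant subsequence equal to $(\lcr,0)$ needs no argument. Otherwise, moving each point by at most $1/n$, we may assume that $v_n$ is a nontrivial solution of \eqref{PL} with $L=L_n$.

By Lemma~\ref{lem:decay}, the bounds \eqref{decay} hold uniformly in $n$. The Laplacians $\Delta v_n$ are uniformly bounded as well. So along a subsequence, $\lambda_n\to\lambda$, and $v_n\to v$ in $C^1_\loc$ and weakly in $W^{2,p}_\loc$. The limit is even in $x$, is nonincreasing in $|x|$ and $r$, and satisfies \eqref{decay}. It also satisfies equation \eqref{PL} with $L=\infty$. On $\{v<1\}$ this follows from \eqref{aeconv}, and on $\{v=1\}$ we have $\Delta v=0$ almost everywhere. Lemma~\ref{lem:force} and dominated convergence show that the flow force of $v$ satisfies $\mathscr S(x)\le0$ for all $x$.

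By monotonicity, $v_\infty(r):=\lim_{x\to\infty}v(x,r)$ exists. Apply the same reasoning to the translates $v(\cdot+j,\cdot)$ as $j\to\infty$. It shows that $v_\infty$ is an $x$-independent solution, satisfies \eqref{decay}, and has $\mathscr S\le0$. Theorem~\ref{thm:conj} forces $v_\infty\equiv0$.

Given $\varepsilon>0$, we can therefore choose $X$ with $v(X,0)<\varepsilon$. For large $n$, monotonicity gives $v_n<\varepsilon$ on $\{|x|\ge X\}$. Together with \eqref{decay}, this shows that $v\in\cK_1$ and that $v_n\to v$ uniformly.

If $v\ne0$, then $\lambda>0$ and $v$ is a monotone solitary wave. If $v=0$, then Lemma~\ref{lem:small} applies to $v_n$ for large $n$. Part \ref{s:low} gives $\lambda\ge\lcr$. Part \ref{s:up} and the last claim of that lemma give $\lambda\le\lcr$.
\end{proof}

\subsection{Global continuation}

\begin{theorem}[Global continuation]\label{thm:global}
Let $\overline{\mathscr C}$ be the connected component of $\mathcal Z_\infty$ that contains $(\lcr,0)$. Then $b$ is unbounded on $\overline{\mathscr C}$.
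\end{theorem}
\begin{proof}
Suppose that $b<\beta$ on $\overline{\mathscr C}$. By Theorem~\ref{thm:speed} and Lemma~\ref{lem:compact}, the set $\mathcal Z_\infty\cap\{b\le\beta\}$ is compact. No connected subset of it joins $(\lcr,0)$ to $\{b=\beta\}$. By Lemma~\ref{lem:whyburn}, it is the union of disjoint compact sets $\mathcal U$ and $\mathcal V$, with $(\lcr,0)\in\mathcal U$ and $b<\beta$ on $\mathcal U$. Choose $\varepsilon>0$ so small that the closed $\varepsilon$-neighborhood of $\mathcal U$ in $[0,\infty)\times\cK_1$ misses $\mathcal V$ and lies in $\{b<\beta\}$.

Theorem~\ref{thm:trunc} and Lemma~\ref{lem:compact} imply that $\lambda_L\to\lcr$ as $L\to\infty$. For large $L$, the set $\mathscr C_L$ thus contains a point at distance less than $\varepsilon$ from $\mathcal U$. Being connected and unbounded, it also contains a point at distance exactly $\varepsilon$. By Lemma~\ref{lem:compact}, these points accumulate, as $L\to\infty$, at an element of $\mathcal Z_\infty\cap\{b\le\beta\}$ whose distance from $\mathcal U$ is $\varepsilon$. That element lies in neither $\mathcal U$ nor $\mathcal V$, a contradiction.
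\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathscr C:=\overline{\mathscr C}\setminus\{(\lcr,0)\}$, relabeled by $c=\lambda^{-1/2}$.

\ref{m:range} The values of $\lambda$ on $\overline{\mathscr C}$ form an interval containing $\lcr$. By Theorems~\ref{thm:global} and~\ref{thm:large}\ref{l:speed}, its infimum is $\lambda_*$. So it contains $(\lambda_*,\lcr)$.

\ref{m:crit} Let $(\lambda_n,v_n)\in\mathscr C$ with $\lambda_n\to\lcr$. Since $\lcr>\lambda_*$, Theorem~\ref{thm:large}\ref{l:speed} shows that $b(v_n)$ is bounded. By Lemma~\ref{lem:compact}, every subsequence accumulates at a point $(\lcr,v)\in\mathcal Z_\infty$. Theorem~\ref{thm:speed} gives $v=0$.

\ref{m:bubble} Let $(\lambda_n,v_n)\in\mathscr C$ with $\lambda_n\to\lambda_*$. If $b(v_n)$ were bounded along a subsequence, then Lemma~\ref{lem:compact} would give a point of $\mathcal Z_\infty$ with $\lambda=\lambda_*$. This contradicts Theorem~\ref{thm:speed}. Hence $b(v_n)\to\infty$. By Theorem~\ref{thm:large}\ref{l:bubble}, any given ball lies in $\{v_n=1\}$ for large $n$, and $\mathbf u=0$ there.

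\ref{m:stag} The set $\{v(0)<1\}$ is relatively open in $\overline{\mathscr C}$ and contains $(\lcr,0)$. By \ref{m:range} and \ref{m:bubble}, it is not all of $\overline{\mathscr C}$. So there is $(\lambda,v)\in\mathscr C$ with $v(0)=1$ that is a limit of waves with $v_n<1$ everywhere. For these waves, the indicator in \eqref{PL} is identically one. Passing to the limit with \eqref{aeconv}, we get
\[
v=G*g,\qquad g:=\lambda N\big(y(1-v)\big)\,v .
\]
The function $g$ is nonincreasing in $|x|$ and $r$, vanishes at infinity, and is not zero.

Let $D$ be a half-space $\{x>a\}$ or $\{\xi\cdot e>a\}$, where $a>0$ and $e$ is a unit vector. Let $\sigma$ be the reflection in $\partial D$. Then $g\circ\sigma\ge g$ in $D$. Equality cannot hold almost everywhere, since $g$ would then be periodic in one direction. For $z\in D$ it follows that
\[
v(\sigma z)-v(z)=\int_D\big(G(z-z')-G(\sigma z-z')\big)\big(g(\sigma z')-g(z')\big)\,dz'>0 .
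\]
Thus $v$ is strictly decreasing in $|x|$ and in $r$, and $\{v=1\}$ consists of the origin alone. At the origin $q=0$, so $\mathbf u=0$ by \eqref{ansatz}. Everywhere else the axial velocity is $cw\ge cq>0$.
\end{proof}

\appendix
\section{Quoted results}\label{sec:app}

The first result is the global bifurcation theorem for positive maps; see also \cite[Section 18]{Amann}.

\begin{theorem}[Dancer \cite{Dancer}]\label{thm:dancer}
Let $\cK$ be a closed convex cone in a Banach space $\mathcal X$, with $\cK\cap(-\cK)=\{0\}$ and $\cK-\cK$ dense. Let $\mathcal F:[0,\infty)\times\cK\to\cK$ be continuous, map bounded sets to precompact sets, and satisfy $\mathcal F(0,v)=\mathcal F(\lambda,0)=0$. Assume that
\[
\mathcal F(\lambda,v)=\lambda Tv+o(\|v\|)\qquad\text{as }v\to0\text{ in }\cK,
\]
uniformly for bounded $\lambda$. Here $T$ is a compact linear operator with $T\cK\subset\cK$ and spectral radius $\varrho>0$. Then the closure of $\{(\lambda,v):v=\mathcal F(\lambda,v),\ v\ne0\}$ contains an unbounded connected set through $(1/\varrho,0)$.
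\end{theorem}

Next we record the standard theory of the obstacle problem; see \cite[Chapters II and IV]{KS}. We write $\dot H^1(\R^5)$ for the completion of $C_c^\infty(\R^5)$ in the Dirichlet norm.

\begin{theorem}\label{thm:obstacle}
Let $g\ge0$ be bounded with compact support in $\R^5$. The functional
\[
\int\Big(\tfrac12|\nabla v|^2-gv\Big)\,dz
\]
has a unique minimizer $v=\mathcal O(g)$ in $\{v\in\dot H^1(\R^5):v\le1\}$. It belongs to $W^{2,p}_\loc$ for all $p<\infty$ and solves $-\Delta v=g\one_{\{v<1\}}$, so that $v=G*(g\one_{\{v<1\}})$. The map $\mathcal O$ is Lipschitz from $L^{10/7}$ to $\dot H^1$.
\end{theorem}

\begin{lemma}[Whyburn \cite{Whyburn}]\label{lem:whyburn}
Let $A_1$ and $A_2$ be disjoint closed subsets of a compact metric space. Either some connected subset meets both, or the space is the union of two disjoint compact sets containing $A_1$ and $A_2$ respectively.
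\end{lemma}

\end{document}
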